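# Flat closing for two-sided flats, and coarse detection of subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ act geometrically on a CAT(0) space containing an $n$-flat $F$. Vavrichek proved that $G$ contains $\mathbb Z^n$ if a neighbourhood of $F$ has three deep complementary components and satisfies her deep and shallow conditions. We prove that two components suffice, with no hypothesis on the remaining components. By Martelli's counterexample to flat closing, the number two is optimal. It follows that flat closing holds in codimension one for CAT(0) manifolds and CAT(0) Poincaré duality groups of every dimension. We also strengthen Vavrichek's subgroup detection theorem for arbitrary finitely generated groups.

## 1. Introduction

Throughout, $G$ acts *geometrically* (properly and cocompactly by isometries) on a proper geodesic space $X$, and $o\in X$ is a base point. We write $N_R(Y)$ for the closed $R$-neighbourhood of $Y$, and $Y\prec Z$ if $Y\subseteq N_R(Z)$ for some $R$. An *$n$-flat* is an isometrically embedded copy of $\mathbb E^n$.

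### Previous results

Gromov's flat closing problem [Gr, §6.B₃] asks whether an $n$-flat in a CAT(0) space $X$ forces $\mathbb Z^n\le G$. Martelli [Mt] recently showed that the answer is no, already for $n=2$.

Positive results are known under global hypotheses. These include real analytic manifolds [BS], isolated flats [HK], Coxeter groups [CH], and, for $\mathbb Z^2$, hierarchically hyperbolic groups [AH]. For flats that separate $X$, the best results I know are the following.

* Schroeder [Sc] treated codimension-one flats in universal covers of closed nonpositively curved Riemannian manifolds. Buyalo [Bu] independently treated 3-manifolds.
* Kapovich and Kleiner [KK2] treated 2-flats for CAT(0) Poincaré duality groups of dimension three.
* Vavrichek [V, Theorem 5.5] treated flats in arbitrary CAT(0) spaces, assuming at least **three** sides.

Here are Vavrichek's hypotheses. A component of $X\setminus N_R(Y)$ is *shallow* if it is $\prec Y$, and *deep* otherwise. The *shallow condition* says that, for each $R$, the union of the shallow components is $\prec Y$. The *deep condition* says that, for each $R$, there is $m$ such that $Y\subseteq N_m(C)$ for every deep component $C$. Her theorem states that if $Y=N_r(F)$ satisfies both conditions and has three deep complementary components, then $F$ is at finite Hausdorff distance from a $\mathbb Z^n$-orbit.

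She deduces this from her subgroup detection theorem [V, Theorem 4.3]. It says that a subgraph $Y$ of a Cayley graph with these three properties is at finite Hausdorff distance from a subgroup, provided $Y$ is *noncrossing*. This means that, for some $k$, every translate of $Y$ lies in the $k$-neighbourhood of one deep component of $X\setminus Y$. Margolis [Mg] later proved a detection theorem without a noncrossing hypothesis, for coarse $PD_n$ subsets of groups of type $FP_{n+1}$ over $\mathbb Z_2$. It also requires three components, which must be essential in a homological sense.

### New results

**Definition.** Let $Y\subseteq X$ be closed and nonempty. A component $U$ of $X\setminus Y$ is *full* if there is a decreasing family of connected sets $C(R)\subseteq U\setminus N_R(Y)$, $R\ge0$, with $Y\prec C(R)$ for every $R$.

Under the deep and shallow conditions, every deep component is full (Lemma 2.2).

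**Theorem A.** *Let $X$ be CAT(0), let $F\subseteq X$ be an $n$-flat with $n\geq1$, and let $r\ge0$.*

1. *If $X\setminus N_r(F)$ has at least two full components, then $G$ contains $\mathbb Z^n$.*
2. *If it has at least three, then some subgroup $\mathbb Z^n\le G$ has orbits at finite Hausdorff distance from $F$.*

Part (1) is the main result. It cannot be proved by finding a subgroup close to $F$, since an irrational hyperplane in Euclidean space has two full sides and is close to no subgroup. Section 7 shows that one full component is not enough, even together with infinitely many deep ones.

**Corollary B.** *Let $X$ be CAT(0). Suppose that $X$ is a topological $(n+1)$-manifold without boundary, or that $G$ is virtually a Poincaré duality group of dimension $n+1$ over $\mathbb Z$. Then $X$ contains an $n$-flat if and only if $G$ contains $\mathbb Z^n$.*

Part (2) of Theorem A follows from a stronger detection theorem, which has no curvature assumption and so applies to all Cayley graphs of finitely generated groups.

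**Theorem C.** *Let $Y\subseteq X$ be closed, and let $U_1,U_2,U_3$ be distinct full components of $X\setminus Y$. Suppose there is $k\geq 0$ such that, for every $g\in G$, we have $gY\cap U_a\subseteq N_k(Y)$ for at least one $a\in\{1,2,3\}$. Then $Y$ is at finite Hausdorff distance from an orbit of a subgroup of $G$.*

This contains [V, Theorem 4.3]. It retains a form of noncrossing, but it drops the shallow condition and assumes nothing about the other components. For example, it applies to the Cayley line of the central $\mathbb Z$ of the first factor in $(\mathbb Z\times F_2)*\mathbb Z$, where the deep condition fails.

**Sources of ideas.** The recurrence arguments descend from [P] and [V]. The observation that a flat meets at most two sides of another flat is from [V, Proposition 5.1]. The study of crossing and branching flats through parallel sets goes back to [Bu, Sc, KK2]. Here a sandwich argument (Lemma 5.3) and two algebraic lemmas (Section 4) take the place of manifold topology.

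## 2. Preliminaries

If $Z$ is closed and $V$ is a component of $X\setminus Z$, then
$$d(x,Z)\le d(x,V)\quad\text{for all }x\notin V,\tag{1}$$
because every path from $x$ to $V$ meets $Z$.

**Lemma 2.1.** *Let $\Gamma_1,\dots,\Gamma_s\le G$, and suppose $Y\not\prec\bigcup_a\Gamma_ao$. Then there are $y_i\in Y$ and $g_i\in G$ such that $g_iy_i$ converges and $g_j^{-1}g_i\notin\bigcup_a\Gamma_a$ for all $i\ne j$.*

*Proof.* Choose $y_i$ with $d(y_i,\bigcup_a\Gamma_ao)\to\infty$, and $g_i$ with $g_iy_i$ bounded. The number $d(g_i^{-1}o,\Gamma_ao)$ tends to infinity and depends only on the coset $\Gamma_ag_i^{-1}$. Pass to a subsequence on which $g_iy_i$ converges and, for each $a$, these cosets are distinct. ∎

When $X$ is CAT(0), we call flats *parallel*, written $P\parallel P'$, if their Hausdorff distance is finite. We put $\Gamma_P=\{g\in G:gP\parallel P\}$. We use the following standard facts.

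**(F1)** If $C$ is closed and convex, then $d(\cdot,C)$ is convex. If $P$ is a flat with $P\prec C$, then $d(\cdot,C)$ is constant on $P$, and $C$ contains a flat parallel to $P$ [BH, II.2.5, II.2.12]. In particular, flats of equal dimension with $P\prec P'$ are parallel.

**(F2)** Let $P,P'$ be nonparallel $(d-1)$-flats, $E$ a $d$-flat, and $C$ a closed convex set. If $P\cup P'\prec E$ and $P\cup P'\prec C$, then $E\prec C$. This follows from (F1), since the convex hull of two nonparallel hyperplanes of $E$ is $E$.

**(F3)** The union $X_P$ of the flats parallel to $P$ is closed and convex. It splits as $P\times W$, the parallels of $P$ being the sets $P\times\{w\}$, and $\Gamma_P$ acts on it by product isometries [BH, II.2.14–15]. A flat $E$ with $P\prec E$ is a union of parallels of $P$. So $E\subseteq X_P$, and $E$ is the product of $P$ with a flat of $W$.

**(F4)** For $H\cong\mathbb Z^k$ in $G$, let $\operatorname{Min}(H)$ be the set on which every element of $H$ attains its minimal displacement. It is nonempty, closed and convex, and splits as $\mathbb E^k\times W'$. The group $H$ acts as a lattice of translations on $\mathbb E^k$ and trivially on $W'$, and its normaliser preserves the splitting [BH, II.7.1].

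**(F5)** Ascending chains of virtually abelian subgroups of $G$ stabilise. Virtually solvable subgroups of $G$ are finitely generated and virtually abelian [BH, II.7.5, II.7.8].

**(F6)** An infinite group acting geometrically on a CAT(0) space has an element of infinite order [Sw, Theorem 11].

The next lemma serves only to compare our hypotheses with Vavrichek's.

**Lemma 2.2.** *If $Y$ satisfies the deep and shallow conditions, then every deep component of $X\setminus Y$ is full. If $X$ is CAT(0), every flat of positive dimension satisfies the shallow condition.*

*Proof.* By the shallow condition, a deep component of $X\setminus N_j(Y)$ contains a deep component of $X\setminus N_{j+1}(Y)$. Iterate this and apply the deep condition.

For the second assertion, [GO] gives a constant $c$ such that, for all $p,x\in X$, some geodesic ray from $p$ passes within $c$ of $x$. Take $p$ in the flat $F$, and suppose $d(x,F)>R+c$. Then $x$ is joined outside $N_R(F)$ to a point of this ray. By convexity, the distance to $F$ increases to infinity along the rest of the ray. So all shallow components of $X\setminus N_R(F)$ lie in $N_{R+c}(F)$. ∎

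## 3. Three sides

*Proof of Theorem C.* Let $C_a(R)$ witness that $U_a$ is full. Choose $m(R)$ with $Y\subseteq N_{m(R)}(C_a(R))$ for $a=1,2,3$. Put $R=m(k)$ and $M=m(R)$.

Let $g\in G$. Some $C_a(k)$ misses $gY$, and so lies in one component $V$ of $X\setminus gY$. By (1), $Y\setminus V\subseteq N_R(gY)$. Hence $Y$ meets at most one of the three sets $gC_a(R)$. It follows that
$$gC_a(R)\cap U_a\ne\emptyset\ \text{ for }a=1,2,3\quad\Longrightarrow\quad gY\subseteq N_M(Y).\tag{2}$$
Indeed, two of these connected sets miss $Y$, so they lie in distinct components $U_a,U_b$. Then $gY\subseteq N_M(U_a)\cap N_M(U_b)\subseteq N_M(Y)$ by (1).

Put $R'=\max(R,M+1)$, $D_a=C_a(R')$ and $L=M+m(R')+1$. Call $\lambda\in G$ *good* if there is $y\in Y$ such that, for each $a$,
$$x\in U_a,\quad d(x,y)\le L,\quad d(x,Y)\ge1\quad\Longrightarrow\quad\lambda x\in U_a.$$
Let $H$ be generated by the elements $\lambda$ such that both $\lambda$ and $\lambda^{-1}$ are good. We claim that every $h\in H$ satisfies
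$$d_{\rm Haus}(hY,Y)\le M\quad\text{and}\quad hD_a\subseteq U_a\quad(a=1,2,3).$$

We induct on word length. Write $h=\lambda g$, with $\lambda$ a generator and $g$ shorter than $h$, and let $y$ witness that $\lambda$ is good. By induction, $gD_a$ lies in $U_a$, stays at distance at least $1$ from $Y$, and has a point within $L$ of $y$. Therefore $hD_a$ meets $U_a$, and (2) gives $hY\subseteq N_M(Y)$. The same argument applies to $h^{-1}$, which has the same length, and gives $Y\subseteq N_M(hY)$. So the connected set $hD_a$ misses $Y$, and therefore lies in $U_a$. This proves the claim. In particular $Ho\prec Y$.

Suppose $Y\not\prec Ho$, and take $y_i,g_i$ from Lemma 2.1. The function $u_a=d(\cdot,X\setminus U_a)$ is 1-Lipschitz, equals $d(\cdot,Y)$ on $U_a$, and vanishes elsewhere. After passing to a subsequence, each sequence $u_a\circ g_i^{-1}$ converges uniformly on bounded sets. Thus $g_j^{-1}g_i$ is good, with witness $y_i$, for all large $i,j$. So $g_j^{-1}g_i\in H$, a contradiction. ∎

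From now on $X$ is CAT(0).

*Proof of Theorem A(2).* Put $Y=N_r(F)$. The complement of a closed convex subset of Euclidean space is a union of open half-spaces, and no three open half-spaces are pairwise disjoint. So $gF\setminus Y$ has at most two components, and $gF$ misses one of three given full components, say $U_a$. It follows that $gY\cap U_a\subseteq N_r(Y)$.

Theorem C gives a subgroup $H$ with orbits at finite Hausdorff distance from $F$. Then $H\le\Gamma_F$, and $H$ has bounded orbits on the factor $W$ of $X_F=F\times W$. It therefore fixes some $w\in W$ and acts geometrically on $F\times\{w\}$. By Bieberbach's theorem, $H$ is virtually $\mathbb Z^n$. ∎

## 4. Two lemmas on abelian subgroups

We use two classical theorems.

* **Gleason–Yamabe** [MZ]. A locally compact group has an open subgroup $L'$ with a compact normal subgroup $K$ such that $L'/K$ is a connected Lie group.
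* **Auslander** [Ra, Theorem 8.24]. Let $\mathcal G$ be a connected Lie group, $S$ a closed connected solvable normal subgroup, and $\Lambda$ a discrete subgroup. Then the closure of the image of $\Lambda$ in $\mathcal G/S$ has solvable identity component.

**Lemma 4.1.** *Let $P$ be a flat. If $Y\prec P$ and $Y\prec\Gamma_Po$, then $Y\prec Ho$ for some finitely generated free abelian subgroup $H\le\Gamma_P$.*

*Proof.* Write $X_P=P\times W$, with $P=P\times\{w\}$. We may take $o\in P$. Let $\Gamma\le\Gamma_P$ be the subgroup, of index at most two, that preserves the orientation of the factor $P$. Let $L$ be the closure of its image in the locally compact group $\operatorname{Isom}(W)$. Choose $K\lhd L'\le L$ by Gleason–Yamabe, and let $\Gamma'\le\Gamma$ be the preimage of $L'$. The image of $\Gamma'$ is dense in $L'$.

The action on $X_P$ is proper and $K$ is compact. So the homomorphism
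$$\Gamma'\longrightarrow\operatorname{Isom}^+(P)\times L'/K$$
has finite kernel and discrete image. Divide by the translations of $P$, and let $M$ be the closure of the image of $\Gamma'$ in $SO(\dim P)\times L'/K$. By Auslander's theorem, $M^\circ$ is solvable.

The projection $M\to L'/K$ is proper and has dense image. So it is onto and has compact kernel. Since $L'/K$ is connected, $M^\circ$ also maps onto it, and hence $M/M^\circ$ is finite. Thus $\Gamma'$ is virtually solvable modulo a finite normal subgroup. Passing to the centraliser of that finite subgroup shows that $\Gamma'$ is virtually solvable. By (F5), it has a finitely generated free abelian subgroup $H$ of finite index.

The hypotheses give $R$ such that $Y\prec\{\gamma o:\gamma\in\Gamma,\ d(\gamma w,w)\le R\}$. The elements of $L$ that move $w$ by at most $R$ form a compact set, which is covered by finitely many right cosets of the open subgroup $L'$. So the relevant elements $\gamma$ lie in finitely many cosets $H\gamma_j$. Hence $Y\prec Ho$. ∎

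**Corollary 4.2.** *Suppose $G$ contains no $\mathbb Z^n$. Let $F$ be an $n$-flat, and let $E_1,\dots,E_s$ be flats with $F\prec E_a$ for each $a$. Then there are $y_i\in F$ and $g_i\in G$ such that $g_iy_i$ converges and, for each $a$, the flats $g_iE_a$ are pairwise nonparallel.*

*Proof.* By Lemma 2.1 it suffices to show that $F\not\prec\bigcup_a\Gamma_{E_a}o$. Otherwise, Lemma 4.1 and (F4) put $F$ in the $R$-neighbourhood of finitely many flats of dimension less than $n$, for some $R$. Inside a ball of radius $t$, a $(2R+1)$-separated subset of this neighbourhood has $O(t^{n-1})$ points. But $F$ contains such subsets of size comparable to $t^n$. ∎

**Lemma 4.3.** *Suppose $G$ contains no $\mathbb Z^{k+1}$, and let $H\le G$ be isomorphic to $\mathbb Z^k$. Then:*

1. *$\operatorname{Min}(H')\prec Ho$ for every finite-index subgroup $H'\le H$;*
2. *$H$ has finite index in its commensurator $\operatorname{Comm}_G(H)$.*

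*Proof.* The centraliser $Z(H')$ acts cocompactly on $\operatorname{Min}(H')$, by the following argument of Ruane [Ru]. Fix a basis $h_1,\dots,h_k$ of $H'$. For each $x\in\operatorname{Min}(H')$, choose $g$ with $g^{-1}x$ in a fixed compact set. By properness, the tuple $(g^{-1}h_ig)_i$ takes only finitely many values. So the chosen elements $g$ lie in finitely many right cosets of $Z(H')$.

Consequently $Z(H')/H'$ acts geometrically on the factor $W'$ in (F4). An element of infinite order in this quotient would give a subgroup $\mathbb Z^{k+1}$. By (F6), the quotient is finite. This proves (1).

Let $M$ be the set of elements that centralise some finite-index subgroup of $H$. It is the ascending union of the virtually abelian groups $Z(\{h^{j!}:h\in H\})$. By (F5) it equals one of them, so $[M:H]<\infty$. Also $M$ is normal in $\operatorname{Comm}_G(H)$.

Let $H_0$ be the intersection of all subgroups of $M$ of index $[M:H]$. It has finite index in $H$ and is normal in $\operatorname{Comm}_G(H)$. Conjugation preserves translation length, and $H_0$ has only finitely many elements of each translation length. So $Z(H_0)$ has finite index in $\operatorname{Comm}_G(H)$. Since $[Z(H_0):H_0]<\infty$, part (2) follows. ∎

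## 5. Walls

Assume the hypothesis of Theorem A(1), and call the given flat $F_0$. Increasing $r$ preserves the hypothesis, so take $r>0$.

A *wall* is a pair $\omega=(F,f)$, where $F$ is an $n$-flat and $f\colon X\to\mathbb R$ is continuous with
$$|f|=d(\cdot,N_r(F)).$$
Such a function is 1-Lipschitz, because a geodesic joining points of opposite sign passes through a zero. Note that $Y\prec F$ if and only if $f$ is bounded on $Y$. We write $\omega'=(F',f')$, $\omega_i=(F_i,f_i)$, and so on. The group acts by $g\omega=(gF,f\circ g^{-1})$.

A sequence of flats *converges* if their distance functions converge uniformly on bounded sets. For walls we also require the functions $f_i$ to converge in this sense. By Arzelà–Ascoli, a sequence of $n$-flats meeting a fixed bounded set has a subsequence converging to an $n$-flat. The same holds for walls.

Define $\omega_0=(F_0,f_0)$ by making $f_0$ positive on one full component and negative on all other components. Fullness gives connected sets $A,B$ and a constant $m$ with
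$$f_0>r\text{ on }A,\qquad f_0<-r\text{ on }B,\qquad F_0\subseteq N_m(A)\cap N_m(B).\tag{3}$$
This is the only consequence of fullness that we use.

A flat $E$ *crosses* $\omega$ if $f$ takes both positive and negative values on $E$.

**Lemma 5.1.** *If $E$ crosses $\omega$, there is a hyperplane $Q\subset E$ such that $f$ is constant on each hyperplane of $E$ parallel to $Q$. Moreover $f$ tends to $+\infty$ on one side of $Q$ and to $-\infty$ on the other.*

We then say that $E$ crosses $\omega$ *along $Q$*. Note that $Q\prec F$.

*Proof.* The set $K=E\cap N_r(F)$ is closed, convex and nonempty. Its complement in $E$ is a union of open half-spaces, on each of which $f$ has constant sign. Half-spaces of opposite signs are disjoint, so they have parallel boundaries. Both signs occur, so all these boundaries are parallel. Thus $K$ is a slab, possibly of width zero.

The convex function $d(\cdot,F)$ is bounded on a hyperplane $Q\subseteq K$, and hence constant on every parallel hyperplane. As a convex function of the remaining coordinate, it exceeds $r$ on both sides of $K$. It therefore tends to infinity in both directions. ∎

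Write $\omega\le\omega'$ if $f'\le m$ on $F$ and $f\ge-m$ on $F'$. This relation is preserved under limits. We do not need it to be transitive.

**Lemma 5.2.** *Let $\omega,\omega'$ be translates of $\omega_0$, and suppose that $F'$ does not cross $\omega$. Then:*

1. *$F$ does not cross $\omega'$;*
2. *if $|f-f'|<r$ on $N_{m+1}(x)$ for some $x\in F$, then $\omega\le\omega'$ or $\omega'\le\omega$.*

*Proof.* We may assume $\omega=\omega_0$. Suppose $f\le0$ on $F'$. By (3), every point of $A$ is at distance greater than $r$ from $F'$. So $f'$ has constant sign on the connected set $A$. Since $F\subseteq N_m(A)$, we get $f'\ge-m$ on $F$ if this sign is positive, and $f'\le m$ on $F$ if it is negative. Either way, Lemma 5.1 gives (1).

In the situation of (2), $A$ meets $N_{m+1}(x)$, so the sign is positive and $\omega'\le\omega$. If instead $f\ge0$ on $F'$, the same argument with $B$ gives (1), and gives $\omega\le\omega'$ in (2). ∎

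Thus crossing is a symmetric relation on the translates of $\omega_0$. We distinguish two cases, and in each we define a $G$-invariant family $\mathcal W$ of walls.

* **Case I:** some two translates of $\omega_0$ cross. Let $\mathcal W=G\omega_0$.
* **Case II:** no two translates cross. Let $\mathcal W$ be the closure of $G\omega_0$. Crossing is an open condition, so no flat of a member of $\mathcal W$ crosses a member of $\mathcal W$.

**Lemma 5.3 (Sandwich lemma).** *Let $\omega_i\in\mathcal W$ converge to a wall $\omega$. Let $n$-flats $E_i$ converge to a flat $E$ on which $f$ is not identically zero. Suppose that neither $F_i$ nor $E_i$ crosses $\omega_j$ when $i\ne j$. If $Y_i\prec F_i$ and $Y_i\prec E_i$ for every $i$, then for all large $i\ne j$,*
$$Y_i\prec F_j\quad\text{or}\quad Y_j\prec F_i.$$

*Proof.* For large $i,j$, we have $|f_i-f_j|<r$ on a closed ball of radius $m+2$ centred on $F_i$. Hence $\omega_i\le\omega_j$ or $\omega_j\le\omega_i$. In Case I this is Lemma 5.2(2). In Case II, apply that lemma to translates of $\omega_0$ approximating $\omega_i$ and $\omega_j$, and pass to the limit. By symmetry, assume $\omega_i\le\omega_j$.

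Suppose $f$ is positive somewhere on $E$. For large $i,j$, the function $f_j$ is then positive somewhere on $E_i$. Since $E_i$ does not cross $\omega_j$, we have $f_j\ge0$ on $E_i$. Also $f_j\le m$ on $F_i$. So $f_j$ is bounded both below and above on $Y_i$, which means $Y_i\prec F_j$.

If $f$ is negative somewhere on $E$, then in the same way $f_i\le0$ on $E_j$, while $f_i\ge-m$ on $F_j$. So $Y_j\prec F_i$. ∎

## 6. Proof of Theorem A(1)

For $n=1$ the result is (F6). Let $n\ge2$, and suppose for a contradiction that $G$ contains no $\mathbb Z^n$.

Steps 1–3 produce, in both cases, the following configuration:

> $(*)$ walls $\omega,\omega'\in\mathcal W$ and a hyperplane $P\subset F'$ with $|f|=1$ on $P$.

Steps 4 and 5 derive a contradiction from it.

### Step 1. No $(n+1)$-flat crosses $\omega_0$

Suppose an $(n+1)$-flat $E$ crosses $\omega_0$ along $Q$. Then $Q\parallel F_0$, so $F_0\prec E$. By Lemma 5.1, every $y\in F_0$ is within a fixed distance of points $y^\pm\in E$ with $f_0(y^\pm)=\pm1$.

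Corollary 4.2 gives $y_i\in F_0$ and $g_i\in G$ such that $g_iy_i$ converges, the flats $g_iF_0$ are pairwise nonparallel, and the flats $g_iE$ are pairwise nonparallel. We may assume that $g_iy_i^+$ and $g_iy_i^-$ converge. Then $g_jE$ crosses $g_i\omega_0$ for all large $i,j$, and so $g_iF_0\prec g_jE$ as above.

For large $i\ne j$, the union $g_iF_0\cup g_jF_0$ is therefore $\prec g_iE$ and $\prec g_jE$. By (F2), $g_iE\parallel g_jE$, a contradiction.

### Step 2. Case I

We first show that *all hyperplanes along which $F_0$ crosses translates of $\omega_0$ are parallel.*

Suppose $F_0$ crosses translates $\omega_1,\omega_2$ along nonparallel hyperplanes $P_1,P_2$. Then $f_2$ is unbounded above and below on $P_1$. Since $P_1\prec F_1$, the flat $F_1$ crosses $\omega_2$, along some hyperplane $Q$. As $f_2$ is bounded on $Q$, this hyperplane is not parallel to $P_1$.

By Lemma 5.2, $F_1$ also crosses $\omega_0$. It does so along a hyperplane parallel to $P_1$, because $F_1$ contains a parallel of $P_1$ and $f_0$ is bounded on it. Hence $Q$ contains a line $\ell$ on which $f_0$ is unbounded above and below.

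We have $\ell\subset F_1$ and $\ell\prec F_2$. By (F3), both $F_1$ and $F_2$ lie in $X_\ell=\mathbb R\times W_\ell$. Thus $P_1\cup P_2\prec X_\ell$. By (F2) and (F1), $X_\ell$ contains a flat $\widetilde F$ parallel to $F_0$.

The $\mathbb R$-coordinate $\lambda$ is affine on $\widetilde F$. For $x,y\in\widetilde F$, the squared distance between their projections to $W_\ell$ is
$$|x-y|^2-(\lambda(x)-\lambda(y))^2.$$
This is a positive semidefinite quadratic form in $x-y$, of rank $n$ or $n-1$. So the projection of $\widetilde F$ is a flat $\overline F$, and $E=\mathbb R\times\overline F$ is a flat of dimension $n+1$ or $n$ containing $\widetilde F$.

The flat $E$ contains a line parallel to $\ell$, so $f_0$ is unbounded above and below on $E$. In particular $E\ne\widetilde F$. Thus $E$ is an $(n+1)$-flat crossing $\omega_0$, contrary to Step 1. This proves the assertion.

Now let $\omega'=\omega_0$, let $\omega$ be a translate crossing it, and let $P\subset F_0$ be a hyperplane on which $f=1$. This gives $(*)$. By the assertion, whenever $gF_0$ crosses a translate of $\omega_0$, it does so along a hyperplane parallel to $gP$. We record two consequences.

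**(Ia)** *If $g\omega_0$ and $g'\omega_0$ cross, then $gP\parallel g'P$.*

Indeed, $gP\cup g'P$ is $\prec gF_0$ and $\prec g'F_0$. These two $n$-flats are not parallel, by Lemma 5.1. Apply (F2).

**(Ib)** *If $gP\prec g'F_0$, then $gP\parallel g'P$.*

Indeed, $g'F_0$ crosses some $g''\omega_0$ along $g'P$. If $gP$ were not parallel to $g'P$, then $gP$, and hence $gF_0$, would cross $g''\omega_0$. Then (Ia) would give $gP\parallel g''P\parallel g'P$, a contradiction.

### Step 3. Case II

**(II)** *If $\omega,\omega'\in\mathcal W$ and $f$ is not identically zero on $F'$, then $F$ and $F'$ are not parallel.*

Suppose they are parallel. Then $|f|$ is a positive constant on $F'$. By Corollary 4.2, there are $g_i$ such that the flats $g_iF$ are pairwise nonparallel and meet a fixed bounded set. Pass to a subsequence on which $g_i\omega$ and $g_iF'$ converge. Lemma 5.3, with $\omega_i=g_i\omega$, $E_i=g_iF'$ and $Y_i=g_iF$, shows that two of the flats $g_iF$ are parallel. This contradiction proves (II).

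To obtain $(*)$, use Corollary 4.2 to find a convergent sequence of translates $\omega_i$ of $\omega_0$, $i\geq1$, with pairwise nonparallel flats, together with a convergent sequence of points $x_i\in F_i$. The set
$$K_i=F_i\cap N_{r+1}(F_{i+1})$$
is a proper closed convex subset of $F_i$. Let $B_i$ be the largest closed ball of $F_i$ that is centred at $x_i$ and contained in $K_i$. It is defined for large $i$, and its radius tends to infinity because the flats converge. Its boundary contains a point $z_i$ with $d(z_i,F_{i+1})=r+1$.

Choose $h_i\in G$ with $h_iz_i$ bounded. After passing to a subsequence, we have $h_iz_i\to z$, $h_i\omega_{i+1}\to\omega$ and $h_i\omega_i\to\omega'$, and the balls $h_iB_i$ converge to a half-space of $F'$. This half-space lies in $N_{r+1}(F)$, and its boundary hyperplane $P$ contains $z$. By (F1), $d(\cdot,F)$ is constant on $P$, and its value is $d(z,F)=r+1$. This gives $(*)$.

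### Step 4. The places where walls diverge lie near one orbit

In either case, take the configuration $(*)$ just constructed. Put $\Gamma=\Gamma_P$ and $\mathcal P=\Gamma\omega\cup\Gamma\omega'$. Every $\omega_1\in\mathcal P$ satisfies $P\prec F_1$. Define
$$Y=\bigcup_{\omega_1,\omega_2\in\mathcal P}\{x\in F_2:|f_1(x)|=1\}.$$
Then $P\subseteq Y$. We claim that $Y\prec\Gamma o$.

If not, Lemma 2.1 gives $y_i\in Y$ and $g_i\in G$ such that $g_iy_i$ converges and the flats $P_i=g_iP$ are pairwise nonparallel. Choose $\omega_i,\omega_i'\in g_i\mathcal P$ with $g_iy_i\in F_i'$ and $|f_i(g_iy_i)|=1$. Then $P_i\prec F_i$ and $P_i\prec F_i'$. Pass to a subsequence with $\omega_i\to\omega_\infty$ and $\omega_i'\to\omega_\infty'$. The function $f_\infty$ is not identically zero on $F_\infty'$.

*In Case I*, (Ia) shows that $\mathcal P=\Gamma\omega_0$. It also shows that no member of $g_i\mathcal P$ crosses a member of $g_j\mathcal P$ when $i\ne j$. Lemma 5.3, with $E_i=F_i'$ and $Y_i=P_i$, gives $P_i\prec F_j$ for some $i\ne j$. By (Ib), $P_i\parallel P_j$, a contradiction.

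*In Case II*, both limit walls lie in $\mathcal W$. By (II), their flats are not parallel. So $f_\infty'$ is also not identically zero on $F_\infty$. Apply Lemma 5.3 twice with $Y_i=P_i$, once to $(\omega_i,F_i')$ and once to $(\omega_i',F_i)$. For large $i\ne j$, we obtain $a,b\in\{i,j\}$ with
$$P_i\cup P_j\prec F_a\quad\text{and}\quad P_i\cup P_j\prec F_b'.$$
By (F2), $F_a\parallel F_b'$. But $d(\cdot,F_\infty')$ is not constant on $F_\infty$, so $d(\cdot,F_b')$ is not constant on $F_a$ when $a,b$ are large. This contradicts (F1), and the claim is proved.

### Step 5. Conclusion

We have $P\subseteq Y\prec\Gamma o$. By Lemma 4.1, $P\prec Ho$ for some free abelian subgroup $H\le\Gamma$, whose rank is at most $n-1$ by assumption. By (F4) and (F1), its rank is exactly $n-1$, and $H$ acts cocompactly by translations on a flat in $\operatorname{Min}(H)$ parallel to $P$. Write this flat as $P\times\{w\}\subseteq X_P=P\times W$. Thus $H$ fixes $w$ and acts on the factor $P$ by translations.

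For $\gamma\in\Gamma$, the orbits of $H$ and of $\gamma H\gamma^{-1}$ are at finite Hausdorff distance from $P$, and hence from each other. So each of these groups is covered by finitely many cosets of the other, and they are commensurable. Thus $\Gamma\le\operatorname{Comm}_G(H)$. Lemma 4.3(2) gives $[\Gamma:H]<\infty$, and therefore
$$Y\prec P\times\{w\}.\tag{4}$$

By (F3), $F'=P\times c$ for a geodesic line $c$ in $W$. Suppose $h\in H$ and $d(hc(t),c)=r+1$. The pair $\omega',h\omega'\in\mathcal P$ then shows that $P\times\{hc(t)\}\subseteq Y$. Since $d(hc(t),w)=d(c(t),w)$, relation (4) bounds $|t|$ independently of $h$. So there is $T$ such that
$$d(hc(t),c)\ne r+1\qquad\text{for all }h\in H\text{ and }t\ge T.$$

Let $S=\{h\in H:d(hc(T),c(T))<r+1\}$. For $h\in S$, continuity forces the whole ray $hc([T,\infty))$ to stay within $r+1$ of $c$. Hence $h\,c(+\infty)\in\{c(+\infty),c(-\infty)\}$.

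The orbit $Hc(T)$ is a bounded subset of the proper space $W$, so it is totally bounded. Thus $H=h_1S\cup\dots\cup h_qS$ for finitely many elements $h_j\in H$. It follows that the $H$-orbit of $c(+\infty)$ is finite.

Let $H'\le H$ be the stabiliser of $c(+\infty)$, a subgroup of finite index. It also fixes $w$, so it fixes pointwise the ray $\sigma$ from $w$ to $c(+\infty)$. Each element of $H'$ therefore has the same displacement on $P\times\sigma$ as on $P\times\{w\}$. Hence
$$P\times\sigma\subseteq\operatorname{Min}(H').$$
But Lemma 4.3(1) gives $\operatorname{Min}(H')\prec Ho\prec P\times\{w\}$, while $\sigma$ is unbounded. This contradiction proves Theorem A(1). ∎

## 7. Codimension one, and sharpness

*Proof of Corollary B.* One implication is (F4). For the other, let $F$ be an $n$-flat with $n\ge1$. By Theorem A(1), it suffices to find two full components.

Suppose first that $X$ is an $(n+1)$-manifold. It is contractible, so Alexander duality gives isomorphisms $\widetilde H_0(X\setminus Z)\cong\check H_c^n(Z)$, natural in the closed set $Z\subsetneq X$. Nearest-point projection $\pi\colon N_R(F)\to F$ is a proper homotopy equivalence. Hence $X\setminus N_R(F)$ has exactly two components for every $R$, and these correspond bijectively under inclusion as $R$ varies.

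Let $C$ be one of them, and let $Z\subseteq N_R(F)$ be its frontier. Since $Z$ separates $C$ from the other component, the map $\pi^*\colon\check H_c^n(F)\to\check H_c^n(Z)$ is nonzero. A proper closed subset of $\mathbb E^n$ has vanishing $\check H_c^n$, so $\pi(Z)=F$. Thus $F\prec C$. Both components of $X\setminus F$ are therefore full.

In the other case, pass to finite index so that $G$ is a $PD_{n+1}$ group. Then $X$ is quasi-isometric to a coarse $PD(n+1)$ space $X'$. We use the coarse Jordan separation theorem of Kapovich and Kleiner [KK1]. It says that each sufficiently large neighbourhood of a coarsely embedded $\mathbb E^n$ in $X'$ has exactly two deep complementary components, and lies within bounded distance of each of them.

The flat $F$ satisfies the shallow condition by Lemma 2.2. By [V, Lemmas 2.8–2.10], quasi-isometries preserve the shallow condition. In its presence they also preserve the deep condition and, after enlarging the neighbourhood, the existence of two deep components. So some $N_r(F)$ satisfies the deep and shallow conditions and has two deep complementary components. These are full by Lemma 2.2. ∎

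**Proposition 7.1.** *There is a geometric action on a CAT(0) space, with a 3-flat $F$ and $r>0$, such that $X\setminus N_r(F)$ has a full component and infinitely many deep components, but $G$ contains no $\mathbb Z^3$.*

*Proof.* Martelli [Mt] constructs a compact locally CAT(0) space $K$ whose universal cover contains a 2-flat $\Pi$, and whose fundamental group contains no $\mathbb Z^2$. Let $\Sigma$ be a closed hyperbolic surface, and let $X$ be the universal cover of the locally CAT(0) space $(K\times\Sigma)\vee S^1$. The deck group is
$$G=(\pi_1K\times\pi_1\Sigma)*\mathbb Z.$$
A subgroup $\mathbb Z^3$ would be conjugate into $\pi_1K\times\pi_1\Sigma$. Its projection to each factor would have rank at most one, which is impossible.

Let $\gamma\subset\mathbb H^2$ be a geodesic line, and put $F=\Pi\times\gamma$ inside one convex copy of $\widetilde K\times\mathbb H^2$ in $X$. For large $r$, the set $N_r(F)$ contains infinitely many lifts of the wedge point in this copy. The branches attached at these lifts give infinitely many deep components.

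Fix one side of $\gamma$, and let $C(R)$ be the product of $\Pi$ with the set of points on that side at distance greater than $r+R$ from $\gamma$. These sets witness a full component. ∎

So "two" cannot be replaced by "one" in Theorem A(1), and "full" cannot be replaced by "deep". In Theorem A(2), "three" cannot be replaced by "two": as noted in [V], a line of irrational slope is a counterexample for $\mathbb Z^2$ acting on $\mathbb E^2$.
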